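\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cost}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regularization of bilinear and sesquilinear forms in the time of matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Horn and Sergeichuk gave an algorithm that reduces an $n$-by-$n$ matrix $A$ over a field or skew field with involution to
\[
S^{\ast}AS=B\oplus J_{n_1}\oplus\dots\oplus J_{n_p},
\]
with $S$ and $B$ nonsingular and with singular Jordan blocks $J_{n_i}$. It uses $O(n^4)$ operations. We compute $S$, $B$, and the $n_i$ deterministically in $O(n^{\omega})$ operations, for every $\omega>2$ such that matrices can be multiplied in $O(n^{\omega})$ operations. This is optimal, since a matrix product can be read off from one regularization. The same bound holds for the unitary staircase form of a real or complex matrix and for the regularizing decomposition of an arbitrary matrix pencil. Over every field it also holds for the Frobenius and Kronecker canonical forms, with transforming matrices. The result on the Frobenius form answers a question stated by Neiger, Pernet, and Villard.
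\end{abstract}

\section{Introduction}

Let $\F$ be a field or skew field, of any characteristic, and let $a\mapsto\widetilde a$ be an involution on it; over a field this may be the identity. Put $A^{\ast}=\widetilde A^{T}$. A \emph{*congruence} is a transformation $A\mapsto S^{\ast}AS$ with $S$ nonsingular. We write $J_k$ for the $k$-by-$k$ matrix with ones on the superdiagonal and zeros elsewhere.

Horn and Sergeichuk \cite[Theorems 1 and 6]{HS} proved that every square matrix $A$ over $\F$ has a \emph{regularizing decomposition}
\begin{equation}\label{reg}
S^{\ast}AS=B\oplus J_{n_1}\oplus\dots\oplus J_{n_p},\qquad S\text{ and }B\text{ nonsingular},
\end{equation}
and that $A$ determines the $n_i$ up to order and $B$ up to *congruence. Their proof, unlike the earlier reductions in \cite{Gab,RS}, is an algorithm. It has up to about $n/2$ stages, each of which transforms a dense matrix. It therefore costs $O(n^4)$ operations, or $O(n^{\omega+1})$ with fast multiplication.

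Here an \emph{operation} is an addition, subtraction, multiplication, inversion, conjugation, or zero test in $\F$. Throughout, $\omega\in(2,3]$ is any number such that $n$-by-$n$ matrices over $\F$ can be multiplied in $O(n^{\omega})$ operations. All of our algorithms are deterministic. They use exact arithmetic, and we make no claims about rounding errors or bit complexity.

Section \ref{s2} presents an algorithm that finds all of (\ref{reg}) in $O(n^{\omega})$ operations, and states that this is optimal. The proofs are in Sections \ref{s3} and \ref{s4}. We know of no earlier subcubic bound for finding $S$. Lower bounds by matrix multiplication for other problems with nonunique answers are given in \cite{BKL}; ours comes from a direct reduction.

Section \ref{s5} treats arbitrary pencils. Van Dooren's staircase algorithm \cite{VD} finds the singular structure of a complex pencil, and Beelen and Van Dooren \cite{BV} reduced its cost to $O(n^3)$. These algorithms do not produce congruences; for a staircase algorithm that does, see \cite{BMX}.

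In Section \ref{s6} we reduce the regular part of a pencil over a field as well. This amounts to finding the Frobenius form of a matrix. Neiger and Pernet \cite{NP} compute the characteristic polynomial in $O(n^{\omega})$ operations. Pernet and Storjohann \cite{PS} attain that bound for the Frobenius form over large fields, with randomization and without a transforming matrix. The best deterministic bound for the Frobenius form known to us is $O(n^{\omega}(\log\log n)^2)$, due to Neiger, Pernet, and Villard \cite[Corollary 5.2]{NPV}, who build on \cite{KG,Sto}. They state as open the question of attaining $O(n^{\omega})$ deterministically and with a transforming matrix \cite[Section 5.1]{NPV}. Theorem \ref{frob} does both.

Our main tool is the algorithm of Zhou, Labahn, and Storjohann \cite{ZLS} for kernels of polynomial matrices, which rests on the approximant bases of \cite{BL,GJV} and is analyzed further in \cite{NP}. Over fields, Lemmas \ref{compress} and \ref{kernel} are essentially in those papers; we prove them because we need skew fields. Lemma \ref{product} uses partial linearization, as in \cite{GSSV,NPV}. Block elimination by kernel bases is used in \cite{LNZ,NP}, and the Smith form is assembled from local forms in \cite{WY}. We combine such elimination with staircase deflation. A stage then costs $O(n^{\omega-1}m)$ operations, in which $m$ is the nullity found at the preceding stage, and these nullities add up to at most $n$.

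Vectors are columns, with scalars on the right, and empty matrices are allowed. By \emph{elimination} we mean finding the pivot columns of a matrix (those that are not combinations of earlier columns), a maximal nonsingular submatrix in these columns, and its inverse. For sizes at most $m$ this takes $O(m^{\omega})$ operations \cite{IMH}: treat the left half of the columns recursively, and then the Schur complement in the right half. The procedure uses block products, $O(m^2)$ zero tests, and at most $m$ inversions, and it does not need commutativity. It solves linear systems, finds null spaces, and extends independent sets to bases.

\section{The fast regularization algorithm}\label{s2}

Let $\R=\F[x]$, in which $x$ is central and $\widetilde x=x$. A \emph{chain} of a pencil $P=A-xA'$ is a sequence of vectors $u_1,\dots,u_\ell$ such that
\[
Au_1=0,\qquad Au_{j+1}=A'u_j\quad(1\le j<\ell).
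\]
Equivalently, $v=u_1+xu_2+\dots+x^{\ell-1}u_\ell$ satisfies $Pv\equiv0\pmod{x^\ell}$. Let $\mu(P)$ be the multiplicity of the eigenvalue $0$, that is, the dimension over $\F$ of the torsion submodule of the cokernel of $P$ over $\F[[x]]$. A \emph{complete system of chains} consists of \emph{closed} and \emph{open} chains with the following properties:
\begin{itemize}
\item the vectors $v$ of the closed chains form a basis of the kernel of $P$ over $\R$, and the last vectors of these chains are linearly independent;
\item the open chains have total length $\mu(P)$;
\item the first vectors of all the chains are linearly independent.
\end{itemize}

The algorithm takes an $n$-by-$n$ matrix $A$ and performs each of the following steps once.

\begin{description}
\item[Step 1] Find a complete system of chains of $A-xA^{\ast}$, of lengths $\ell_1,\dots,\ell_p$. Let $U$ have their vectors as its columns, chain by chain. Put $N=J_{\ell_1}\oplus\dots\oplus J_{\ell_p}$, so that
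\begin{equation}\label{chain}
AU=A^{\ast}UN.
\end{equation}
Form $F$ from the identity matrix of the size of $N$ by deleting the columns that correspond to the last vectors of the closed chains. Put $H=F^{\ast}NF$; this matrix is strictly upper triangular.

\item[Step 2] Find $Y$ such that $U^{\ast}AY=F$, and find $Z$ such that the columns of $[U\;Z]$ are a basis of the null space of $U^{\ast}A$. Put $B=Z^{\ast}AZ$.

\item[Step 3] Solve
\begin{equation}\label{eqX}
B^{\ast}X-BXH^{\ast}=Z^{\ast}AYH^{\ast}-Z^{\ast}A^{\ast}Y
\end{equation}
for $X$. Put $Y_1=Y+ZX$ and $Z_1=Z-UFY_1^{\ast}A^{\ast}Z$.

\item[Step 4] With $D=Y_1^{\ast}AY_1$, solve
\begin{equation}\label{eqV}
V-HVH^{\ast}=DH^{\ast}-D^{\ast}
\end{equation}
for $V$, and put $Y_2=Y_1+UFV$. Every chain vector $u_j$, except the last vector of a closed chain, corresponds to a column of $F$ and hence to a column $y_j$ of $Y_2$. Let $S$ consist of the columns of $Z_1$, followed by $u_1,y_1,u_2,y_2,\dots$ for each chain in turn.
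\end{description}

\begin{theorem}\label{main}
Let $\F$ be a field or skew field with an involution.

\noindent(a) The algorithm produces a regularizing decomposition \eqref{reg} of $A$, in which $n_i=2\ell_i-1$ for a closed chain and $n_i=2\ell_i$ for an open chain. It can be carried out in $O(n^{\omega})$ operations.

\noindent(b) Two $n$-by-$n$ matrices can be multiplied with $O(n^2)$ operations and one call, on a matrix of size $6n+1$, to any algorithm that returns $S$ and $n_1,\dots,n_p$ as in \eqref{reg}.

Thus, for each $\theta>2$, regularization is possible in $O(n^{\theta})$ operations if and only if matrix multiplication is.
\end{theorem}

Say that a square matrix is in \emph{staircase form} if it is nonsingular, or if it has the form
\[
\begin{bmatrix}A_{(1)}&\ast&0\\ \ast&\ast&E\\0&0&0_{m}\end{bmatrix},
\]
in which the diagonal blocks are square, $m>0$ is the nullity of the matrix, $E$ has linearly independent rows, and $A_{(1)}$ is in staircase form. The unitary reduction in \cite[Theorems 2 and 6(d)]{HS} produces this form.

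\begin{theorem}\label{unitary}
Let $\F=\mathbb R$, or let $\F=\mathbb C$ with the identity or complex conjugation as the involution. A real orthogonal (respectively, unitary) $Q$ such that $Q^{\ast}AQ$ is in staircase form can be found with $O(n^{\omega})$ real operations and $n$ square roots.
\end{theorem}

\begin{proof}
Compute (\ref{reg}). Let $\V_0$ be spanned by the columns of $S$ that belong to $B$. For $k\ge1$ let $\V_k$ be spanned by those that are $k$th from the end in their Jordan blocks. Apply the Gram--Schmidt process to the columns in the order $\V_1,\V_3,\dots,\V_0,\dots,\V_4,\V_2$. This costs $O(n^{\omega})$ if we treat the first half recursively, subtract the projections from the second half by matrix products, and then treat that half recursively. List the resulting groups of vectors in the order $0,\dots,3,2,1$ to obtain $Q$.

Let $\V'$ be the sum of the $\V_k$ with $k\ne2$. Then $\V_1$ is the null space of $A^{\ast}$, and $\V'=\{z:z^{\ast}A\V_1=0\}$. Group 1 of the new vectors spans $\V_1$, and the groups other than 2 span $\V'$. This gives the zero blocks and the independence of the rows of $E$. The form induced on $\V'/\V_1$ is the direct sum of $B$ and the $J_{n_i-2}$ with $n_i>2$, and the remaining new vectors are adapted to the corresponding flag in it. By induction, $A_{(1)}$ is in staircase form.
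\end{proof}

\section{Kernels and Chains}\label{s3}

Fix $\eps$ with $0<\eps<\omega-2$, put $\gamma=\omega-1-\eps>1$, and define
\[
\cost(m)=m^{\omega}(n/m)^{1+\eps}=m^{\gamma}n^{1+\eps}.
\]
We shall use the inequalities
\begin{equation}\label{cost}
mn^{1+\eps}\le\cost(m)\le mn^{\omega-1}\qquad(1\le m\le n).
\end{equation}
Polynomials of degree at most $d$ over any ring, commutative or not, can be multiplied with $O(d^{1+\eps})$ ring operations \cite{CK}. Hence polynomial matrices of size $m$ and degree $d$ can be multiplied in $O(m^{\omega}d^{1+\eps})$ operations. Over a field, division with remainder and the extended Euclidean algorithm also cost $O(d^{1+\eps})$ \cite{GG}.

For an integer tuple $s$, write $|s|=\sum s_i$ and $\deg_s v=\max_i(\deg v_i+s_i)$. A matrix $K$ over $\R$ has \emph{type} $(s,t)$ if $\deg K_{ij}\le t_j-s_i$. Its \emph{leading matrix} $K^{\infty}$ then consists of the coefficients of $x^{t_j-s_i}$. A product of matrices of types $(s,t)$ and $(t,u)$ has type $(s,u)$, and the leading matrices multiply. We call $K$ \emph{reduced} if $K^{\infty}$ has independent columns; in that case $\deg_s Kv=\deg_t v$ for all $v$. A matrix \emph{has weights} $s$ if it has type $(0,s)$ and all $s_j\ge0$. Ranks are taken over the skew field of fractions of $\R$.

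\begin{lemma}\label{product}
Let $1\le m\le2n$. Let $P$ and $K$ have $O(m)$ rows and columns, and let $P$ have weights with sum $O(n)$. Let $f_1,f_2,\dots$ be powers of $x$, or any monic polynomials if $\F$ is a field, of total degree $O(n)$. Suppose that column $j$ of $K$ has degree less than $\deg f_j$. Then $PK$, with column $j$ reduced modulo $f_j$, can be computed in $O(\cost(m))$ operations.
\end{lemma}

\begin{proof}
Put $d=\lceil n/m\rceil$. Cut the columns of $P$ into pieces of degree less than $d$. This gives $P=\bar PE$, in which $\bar P$ has $O(m)$ columns and each row of $E$ has one nonzero entry, a power of $x^d$. Compute $EK$ with column $j$ reduced modulo $f_j$. Each row is a row of $K$ or is $x^d$ times the preceding row, so it costs $O(n^{1+\eps})$. Cut the result in the same way as $\bar KE'$; again $\bar K$ has $O(m)$ columns. Now compute $\bar P\bar K$, form $(\bar P\bar K)E'$, and reduce its columns.
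\end{proof}

In particular, suppose that $P$ has weights $s$, that $K$ has type $(s,t)$ with $t\ge0$, and that $|s|,|t|=O(n)$. Taking $f_j=x^{t_j+1}$, we obtain $PK$ itself in $O(\cost(m))$ operations.

\begin{lemma}\label{compress}
Let $P$ be $r$-by-$c$ with weights $s$, in which $1\le r\le2n$, $c=O(r)$, and $|s|\le n$. Let $\sigma$ be the power of $2$ with $n/r<\sigma\le2n/r$. In $O(\cost(r))$ operations one can find a reduced basis $Q=[Q'\;Q'']$, of some type $(s,t)$ with $|t|\le3n$, of the module $\{v:Pv\equiv0\pmod{x^{\sigma}}\}$, such that
\[
PQ=[0\;\;x^{\sigma}G].
\]
The matrix $G$ has fewer than $2r$ columns, and it has weights $t_j-\sigma$ whose sum is at most $|s|$.
\end{lemma}

\begin{proof}
For every power $\sigma$ of $2$ and every tuple $s$, we construct a reduced basis of degree at most $\sigma$ with
\begin{equation}\label{bounds}
s_j\le t_j\le s_j+\sigma,\qquad |t|\le|s|+r\sigma .
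\end{equation}
For $\sigma=1$, apply elimination to $P(0)$, taking its columns in order of nondecreasing $s_j$. For a pivot column $j$, take the vector $xe_j$ and $t_j=s_j+1$. For any other column, take the null vector of $P(0)$ that expresses it by earlier pivot columns, and $t_j=s_j$. These vectors form a basis, and its leading matrix is unit triangular in the chosen order.

To pass from $\sigma$ to $2\sigma$, construct $Q_1$ of type $(s,t')$ for $P$, and then $Q_2$ of type $(t',t)$ for $x^{-\sigma}PQ_1$. Their product $Q_1Q_2$ is as required. The construction for $\sigma$ uses only $P\bmod x^{\sigma}$, so the recursion costs $O(r^{\omega}\sigma^{1+\eps})=O(\cost(r))$.

Column $j$ of $PQ$ has degree at most $t_j$, so it vanishes if $t_j<\sigma$. Put these columns of $Q$ in $Q'$. At most $|t|/\sigma<2r$ columns remain, and for them $0\le t_j-\sigma\le s_j$ by (\ref{bounds}). Lemma \ref{product} computes $G$.
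\end{proof}

\begin{lemma}\label{kernel}
Let $P$ be $r$-by-$c$ with weights $s$, in which $r,c\le m\le n$ and $|s|\le n$.

\noindent(a) If $K$ is a reduced basis of type $(s,t)$ of the kernel of $P$, then $K$ has a left inverse over $\R$, the number $|t|$ depends only on $P$ and $s$, and $|t|\le|s|$. If $P^{\infty}$ has independent rows, then $\dim_{\F}\R^r/P\R^c=|s|-|t|$.

\noindent(b) Such a basis can be found in $O(\cost(m))$ operations.
\end{lemma}

\begin{proof}
(a) The image of $P$ is free, so the kernel is a direct summand and $K$ has a left inverse. Let $\rho$ be the rank of $P$. For large $d$, the space $\mathcal E_d=\{v:\deg_s v<d\}$ has dimension $cd-|s|$, and it meets the kernel in dimension $(c-\rho)d-|t|$. This determines $|t|$ and gives
\[
\dim P\mathcal E_d=\rho d-|s|+|t|.
\]
A vector in $P\mathcal E_d$ has degree less than $d$ and is determined by its entries in $\rho$ independent rows. Hence $|t|\le|s|$.

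If $P^{\infty}$ has independent rows, then $\rho=r$, and the vectors of degree less than $d$, taken modulo $P\mathcal E_d$, form a space of dimension $|s|-|t|$. For large $d$ each of these spaces maps onto the next, since $P^{\infty}$ is onto. So these maps are isomorphisms, and their direct limit is $\R^r/P\R^c$.

(b) After adding zero rows, we may assume that $r\le2m$ is a power of $2$ and that $c\le4r$. Apply Lemma \ref{compress}. If $K'$ is a reduced kernel basis of $G$, then $Q(I\oplus K')$ is a reduced kernel basis of $P$.

If $r=1$, then $G$ has at most one column and $K'$ is immediate. Otherwise, divide the rows of $G$ into halves $G_1$ and $G_2$. Recursively find a reduced kernel basis $K_1$ of $G_1$ and then a reduced kernel basis $K_2$ of $G_2K_1$, and put $K'=K_1K_2$. Both calls have $r/2$ rows and fewer than $2r$ columns, and by (a) their weights have sum at most $n$. Lemma \ref{product} applies to all the products. The total cost is $O(\sum_k2^k\cost(r/2^k))$, which is $O(\cost(r))$ because $\gamma>1$.
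\end{proof}

The next lemma is the source of the speed of the algorithm.

\begin{lemma}\label{chains}
A complete system of chains of a pencil $P$ with at most $n$ rows and columns can be found in $O(n^{\omega})$ operations.
\end{lemma}

\begin{proof}
Step 1: Using the weights $(1,\dots,1)$, find reduced kernel bases $K$ of $P$ and $L$ of $P^{\ast}$. The columns of $K$ give the closed chains. By Lemma \ref{kernel}(a), $K(0)$ and $L(0)$ have independent columns, so we can extend them to nonsingular constant matrices $[E\;K(0)]$ and $[E'\;L(0)]$. Then $[E\;K]$ and $[E'\;L]$ are invertible over $\F[[x]]$, and
\begin{equation}\label{square}
[E'\;L]^{\ast}P[E\;K]=P_0\oplus0,
\end{equation}
in which $P_0=E'^{\ast}PE$ is a square pencil of full rank.

Step 2: Suppose that $P_k$ is a square polynomial matrix of size and rank $m_k>0$, whose weights have sum at most $n$. Find a maximal nonsingular submatrix of $P_k(0)$. Let $P_k'$ consist of the rows of $P_k$ that meet it, and let $P_k''$ consist of the other rows. Let $E_k$ consist of the columns of the identity matrix that select its columns. Find a reduced kernel basis $K_k$ of $P_k'$, and let $m_{k+1}$ be its number of columns.

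The columns of $K_k(0)$ are a basis of the null space of $P_k'(0)$, which is also the null space of $P_k(0)$. Hence $P_{k+1}=x^{-1}P_k''K_k$ is a polynomial matrix. Up to the order of the rows,
\begin{equation}\label{stage}
P_k[E_k\;K_k]=\begin{bmatrix}P_k'E_k&0\\P_k''E_k&I\end{bmatrix}\begin{bmatrix}I&0\\0&xP_{k+1}\end{bmatrix}.
\end{equation}
Both $[E_k\;K_k]$ and the first factor on the right are invertible modulo $x$. Thus $P_{k+1}$ has full rank, and in particular it has no zero column. If $K_k$ has type $(s,t)$, then $P_{k+1}$ has weights $t_j-1\ge0$, whose sum is at most $|s|-m_{k+1}$. So the process ends with an empty matrix, and
\begin{equation}\label{sum}
m_1+m_2+\cdots\le n.
\end{equation}

Step 3: Starting from empty matrices at the end, define
\begin{equation}\label{back}
X_k=[E_k\;\;K_kX_{k+1}],\qquad \Delta_k=I\oplus x\Delta_{k+1}.
\end{equation}
By (\ref{stage}) and induction, $P_kX_k=Y_k\Delta_k$ for some $Y_k$, and both $X_k$ and $Y_k$ are invertible modulo $x$. Write $\Delta_0=\operatorname{diag}(x^{\ell_1},x^{\ell_2},\dots)$. By (\ref{square}) and (\ref{sum}),
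\[
\mu(P)=\sum_j\ell_j=\sum_{k\ge1}m_k\le n .
\]
If $\ell_j>0$, then (\ref{square}) shows that column $j$ of $EX_0$, reduced modulo $x^{\ell_j}$, is a chain of $P$ of length $\ell_j$. Take these as the open chains. The first vectors of all the chains are columns of the nonsingular matrix $[EX_0(0)\;K(0)]$, so the system is complete.

We never compute the $X_k$ in full. Their columns correspond to the last $m_k$ columns of $X_0$, and we keep each one only modulo its own $x^{\ell_j}$. By Lemmas \ref{product} and \ref{kernel}, the work for index $k$ in Steps 2 and 3 is $O(\cost(m_k))$. By (\ref{cost}) and (\ref{sum}), the total is $O(n^{\omega-1}\sum_k m_k)=O(n^{\omega})$.
\end{proof}

\begin{lemma}\label{stein}
Let $T_0$, $T_1$, and $M$ be square matrices of size at most $n$, with $T_0$ nonsingular and $M$ nilpotent. The equation $T_0X-T_1XM=E$ has the unique solution
\begin{equation}\label{series}
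X=\sum_{k\ge0}(T_0^{-1}T_1)^kT_0^{-1}EM^k,
\end{equation}
and it can be computed in $O(n^{\omega})$ operations.
\end{lemma}

\begin{proof}
Iterating the equation gives (\ref{series}). To compute $X$, find a complete system of chains of
\[
P=\begin{bmatrix}T_0-xT_1&-E\\0&M-xI\end{bmatrix}.
\]
Since $T_0-xT_1$ is invertible over $\F[[x]]$, there are no closed chains and $\mu(P)$ is the size of $M$. Let $U_1$ and $U_2$ be the two block rows of the matrix of chain vectors. Then $U_2$ is square, and for a direct sum $N$ of Jordan blocks we have
\[
T_0U_1-EU_2=T_1U_1N,\qquad MU_2=U_2N.
\]
A null vector of $P(0)$ is determined by its lower part. So the columns of $U_2$ are Jordan chains of $M$ with independent first vectors, and $U_2$ is nonsingular. The solution is $X=U_1U_2^{-1}$.
\end{proof}

The following consequence removes a factor $\log\log n$ from \cite[Corollary 4.2]{NPV}.

\begin{corollary}\label{krylov}
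Let $T$ be $n$-by-$n$. Given vectors $w_i$ and positive integers $d_i$ with $\sum d_i\le n$, all the vectors $T^jw_i$ with $0\le j<d_i$ can be computed in $O(n^{\omega})$ operations.
\end{corollary}

\begin{proof}
Solve $X-TX(\bigoplus_i J_{d_i})=E$, in which the $i$th block column of $E$ is $[w_i\;0\;\cdots\;0]$.
\end{proof}

\section{The Regularizing Decomposition and Its Cost}\label{s4}

The pencil $J_k-xJ_k^{\ast}$ splits into two parts: its even rows and odd columns, and its odd rows and even columns. If $k=2\ell$, these parts are
\begin{equation}\label{halves}
J_\ell-xI_\ell\qquad\text{and}\qquad I_\ell-xJ_\ell^{T},
\end{equation}
so the kernel is zero and $\mu=\ell$. If $k=2\ell-1$, the first matrix in (\ref{halves}) loses its last row and the second loses its last column. Then $\mu=0$, and the kernel is generated by
\begin{equation}\label{gen}
e_1+xe_3+\dots+x^{\ell-1}e_{2\ell-1}.
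\end{equation}

\begin{lemma}\label{isotropic}
The columns of the matrix $U$ in Step 1 are independent, and $U^{\ast}AU=0$. The matrices $Y$ and $Z$ in Step 2 exist, and $B$ is nonsingular.
\end{lemma}

\begin{proof}
The assertions do not depend on the basis. By the existence part of \cite[Theorem 1]{HS}, we may assume that $A$ is the direct sum of a nonsingular $B_0$ and singular Jordan blocks. Number the basis vectors within each Jordan block from $1$. Let $\U$ be spanned by the odd-numbered ones, and write $\U=\U_o\oplus\U_e$ according as the block has odd or even size. The space $A^{\ast}\U$ is spanned by the even-numbered vectors, and its preimage under $A$ is $\U$. Hence every chain lies in $\U$.

The vectors (\ref{gen}) form a reduced kernel basis of $A-xA^{\ast}$. The coefficients of any two kernel bases span the same space, and by Lemma \ref{kernel}(a) any two reduced bases have equally many coefficients. So the vectors of the closed chains are a basis of $\U_o$. There is one closed chain for each block of odd size. Counting dimensions, we see that their first vectors span $\U_o\cap\ker A$ and their last vectors span $\U\cap\ker A^{\ast}$.

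Project the open chains to $\U_e$ along $\U_o$. The projections are chains, and by the preceding paragraph their first vectors are independent. Since $AA^{\ast}$ is the identity on $\U_e$, they satisfy $A^2u_1=0$ and $A^2u_{j+1}=u_j$. Thus they are Jordan chains of $A^2$, and all their vectors are independent. Their total length is $\mu(A-xA^{\ast})=\dim\U_e$. Consequently, the columns of $U$ are a basis of $\U$, and $U^{\ast}AU=0$.

The rows of $U^{\ast}A$ that belong to the last vectors of the closed chains are zero, and the other rows are independent. So $Y$ exists. The null space of $U^{\ast}A$ is the direct sum of $\U$ and the space of $B_0$, and on it the form has the matrix $0\oplus B_0$. So $Z$ exists and $B$ is *congruent to $B_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Lemma \ref{chains} performs Step 1, and elimination performs Step 2. Since $B$ is nonsingular and $H$ is nilpotent, Lemma \ref{stein} solves (\ref{eqX}) and (\ref{eqV}). The cost is therefore $O(n^{\omega})$.

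The matrix $[U\;Y\;Z]$ is nonsingular, because $[U\;Z]$ is a basis of the null space of $U^{\ast}A$ and $U^{\ast}AY=F$ is a basis of its range. Steps 3 and 4 are block elementary column operations on this matrix, so $S$ is nonsingular. By (\ref{chain}), every matrix $W$ with $n$ rows satisfies $W^{\ast}AU=(U^{\ast}AW)^{\ast}N$. Hence
\begin{equation}\label{pairing}
U^{\ast}AY_i=F,\qquad Y_i^{\ast}AU=F^{\ast}N\qquad(i=1,2),
\end{equation}
and both $Z$ and $Z_1$ are orthogonal to $U$ on both sides. It follows that $Z_1^{\ast}AZ_1=B$. Since $F^{\ast}F=I$, we also have
\begin{align*}
Z_1^{\ast}AY_1&=Z^{\ast}AY_1-Z^{\ast}AY_1F^{\ast}F=0,\\
(Y_1^{\ast}AZ_1)^{\ast}&=Z^{\ast}A^{\ast}Y_1-Z^{\ast}AY_1H^{\ast}=0;
\end{align*}
the last equality is (\ref{eqX}). So $Z_1$ is orthogonal to $Y_2$ on both sides.

By (\ref{pairing}), the matrix $\Theta=Y_2^{\ast}AY_2$ equals $D+HV+V^{\ast}$. Equation (\ref{eqV}) says that $\Theta^{\ast}=\Theta H^{\ast}$. Therefore $\Theta=H\Theta^{\ast}=H\Theta H^{\ast}$, and $\Theta=0$ because $H$ is nilpotent. Outside $B$, the only nonzero entries of $S^{\ast}AS$ are now those in (\ref{pairing}), namely $u_j^{\ast}Ay_j=1$ and $y_j^{\ast}Au_{j+1}=1$ within each chain. They form the asserted Jordan blocks.

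(b) To multiply $n$-by-$n$ matrices $M_1$ and $M_2$, put
\[
T=\begin{bmatrix}J_n^T&0&0\\M_2&0&0\\0&M_1&0\end{bmatrix},\qquad
A=[I_{3n}\;\;{-e_1}],\qquad A'=[T\;\;0].
\]
The matrix $T$ is nilpotent, and for $1\le j\le n$ the third block of $T^{j+1}e_1$ is column $j$ of $M_1M_2$. Regularize the matrix $\mathcal A$ of size $6n+1$ given by
\begin{equation}\label{double}
\mathcal A=\begin{bmatrix}0&A\\A'^{\ast}&0\end{bmatrix},\qquad
\mathcal A-x\mathcal A^{\ast}=\begin{bmatrix}0&A-xA'\\A'^{\ast}-xA^{\ast}&0\end{bmatrix}.
\end{equation}
The lower left pencil has zero kernel, since $A^{\ast}$ has independent columns. So the kernel of $\mathcal A-x\mathcal A^{\ast}$ is generated by the column $v$ with blocks $0$, $\sum_jx^jT^je_1$, and $1$. Hence exactly one Jordan block has odd size. If $s_1,s_2,\dots$ are the corresponding columns of $S$, then by (\ref{gen}) the vector $s_1+xs_3+\cdots$ also generates the kernel. It equals $v\alpha$ for a nonzero $\alpha\in\F$, which is the last entry of $s_1$. Multiplying at most $n^2$ entries of $S$ on the right by $\alpha^{-1}$ gives $M_1M_2$.
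\end{proof}

\section{Regularization of an Arbitrary Pencil}\label{s5}

If $S$ is as in Theorem \ref{main}, then $S^{\ast}(A-xA^{\ast})S$ is the direct sum of $B-xB^{\ast}$ and the pencils $J_{n_i}-xJ_{n_i}^{\ast}$. So the selfadjoint decomposition in \cite[Theorem 7]{HS} costs $O(n^{\omega})$ operations. The algorithm also handles pencils without symmetry. By a \emph{singular Kronecker block} we mean one of the two matrices (\ref{halves}), the first without its last row, or the second without its last column.

\begin{theorem}\label{pencil}
Let $A-xA'$ be a pencil over $\F$ with at most $n$ rows and columns. In $O(n^{\omega})$ operations one can find nonsingular $S_1$ and $S_2$ such that $S_1^{\ast}(A-xA')S_2$ is the direct sum of singular Kronecker blocks and a pencil $B_1-xB_2$ with $B_1$ and $B_2$ nonsingular.
\end{theorem}

\begin{proof}
Apply the algorithm to the matrix $\mathcal A$ defined from $A$ and $A'$ by (\ref{double}). Say that a vector is of the first or second \emph{kind} if it is supported in the first or second block. In Step 1, treat the two off-diagonal pencils separately, so that all vectors of a chain have the same kind. The systems in Step 2 then split. We choose each column of $Y$ of the kind opposite to its chain, and each column of $Z$ of one of the two kinds.

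Call a matrix indexed by these vectors \emph{even} if its nonzero entries join vectors of the same kind, and \emph{odd} if they join vectors of opposite kinds. Then $H$ is even, while $F$, $B$, $Z^{\ast}\mathcal AY$, and $Z^{\ast}\mathcal A^{\ast}Y$ are odd. By (\ref{series}), $X$ is even. Consequently $FY_1^{\ast}\mathcal A^{\ast}Z$ is even, $D$ and $V$ are odd, and $FV$ is even. Thus Steps 3 and 4 preserve the kinds, and a permutation of columns turns $S$ into $S_1\oplus S_2$.

Now read off the upper right block of the transformed pencil. Since $B$ is odd and nonsingular, it contributes a pencil $B_1-xB_2$ with both coefficients nonsingular. The kinds alternate along each Jordan block, so each Jordan block contributes one singular Kronecker block.
\end{proof}

\section{Reduction of the Regular Part}\label{s6}

In this section $\F$ is a field with the identity involution. A square matrix $T$ makes $\F^n$ into the $\R$-module $\R^n/(xI-T)\R^n$, on which $x$ acts as $T$. The \emph{companion matrix} of a monic $h$ is the matrix of multiplication by $x$ on $\R/(h)$ in the basis $1,x,x^2,\dots$. The \emph{Frobenius form} of $T$ is the direct sum of the companion matrices of its invariant factors.

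\begin{theorem}\label{frob}
Over any field, $O(n^{\omega})$ operations suffice to find, for an $n$-by-$n$ matrix $T$, a nonsingular $S$ such that $S^{-1}TS$ is in Frobenius form. Consequently, in Theorem \ref{pencil} one can also require that $B_2=I$ and that $B_1$ be in Frobenius form, which gives the Kronecker canonical form.
\end{theorem}

We need three lemmas. Call a matrix \emph{polycyclic} if it is block upper triangular and its diagonal blocks are companion matrices.

\begin{lemma}\label{polycyclic}
A similarity that makes a nonsingular $T$ polycyclic can be found in $O(n^{\omega})$ operations.
\end{lemma}

\begin{proof}
Let $\W_j$ be the submodule generated by $e_1,\dots,e_j$. We first find, by bisection, the index $j$ with $\dim\W_{j-1}\le n/2<\dim\W_j$.

We maintain indices $a<b$ with $\dim\W_a\le n/2<\dim\W_b$, the number $\dim\W_b$, and a matrix $P$ whose columns generate the relations among $e_{a+1},\dots,e_b$ in $\W_b/\W_a$. This matrix has $r=b-a$ rows, at most $2r$ columns, and weights with sum at most $n$, and $P^{\infty}$ has independent rows. Initially $a=0$, $b=n$, and $P=xI-T$.

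If $r>1$, put $i=\lfloor(a+b)/2\rfloor$. Let $P_1$ consist of the first $i-a$ rows of $P$, let $P_2$ consist of the other rows, and find a reduced kernel basis $K$ of $P_2$. Then $P_2$ presents $\W_b/\W_i$, and $P_1K$ presents $\W_i/\W_a$. Both have leading matrices with independent rows; for $P_1K$ this holds because $K^{\infty}$ is a basis of the null space of $P_2^{\infty}$. Lemma \ref{kernel}(a) gives $\dim\W_b/\W_i$, and hence tells us which half to keep.

Apply Lemma \ref{compress} to the presentation of that half, and replace it by $G$. This restores the bound on the number of columns. The leading matrix still has independent rows, because $Q^{\infty}$ is nonsingular. The columns of $G$ generate the module of all $w$ such that $x^{\sigma}w$ is a relation. This is the module of relations itself, since $T$ is nonsingular. The bisection step costs $O(\cost(r))$, so all the steps together cost $O(n^{\omega})$.

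Next find a reduced kernel basis of $[xI-T\;\;e_1\;\cdots\;e_{j-1}]$. By Lemma \ref{kernel}(a), its first $n$ rows have at most $2n$ coefficient vectors, and we claim that they span $\W_{j-1}$. Comparing coefficients from the highest degree downward shows that they lie in $\W_{j-1}$. Conversely, let $\chi$ be the characteristic polynomial of $T$. For $i<j$, the polynomial vector $\chi(x)(xI-T)^{-1}e_i$ is the upper part of a kernel vector, and its coefficients span the submodule generated by $e_i$.

Extract a basis of $\W_{j-1}$. Append the first $\dim\W_j/\W_{j-1}$ of the vectors $e_j,Te_j,\dots$, computed by Corollary \ref{krylov}, and extend to a basis of $\F^n$. In this basis $T$ is block upper triangular with three diagonal blocks. The middle one is a companion matrix, and the other two have size at most $n/2$. Treat these two recursively. The total cost is $O(\sum_k2^k(n/2^k)^{\omega})=O(n^{\omega})$.
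\end{proof}

\begin{lemma}\label{separate}
Let $T$ be polycyclic. In $O(n^{\omega})$ operations one can find pairwise coprime monic polynomials $g$ and a similarity from $T$ to $\bigoplus_gT_g$, in which $T_g$ is polycyclic and its diagonal blocks are companion matrices of powers of $g$.
\end{lemma}

\begin{proof}
Write the polynomials $h$ of the diagonal blocks as products of powers of pairwise coprime polynomials $g$. Bernstein's algorithm \cite{Ber} does this with multiplications, exact divisions, and greatest common divisors only, in $O(n^{1+\eps})$ operations. If $h=\prod q_i$ is such a product, then the polynomials $x^jh/q_i$ with $0\le j<\deg q_i$ form a basis of $\R/(h)$. In it the companion matrix of $h$ splits into those of the $q_i$. All these bases cost $O(n^2)$. So we may assume that each diagonal block belongs to a power of a single $g$, which we call its \emph{color}. It remains to annihilate the blocks that join different colors; a permutation then finishes the reduction.

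Any interval of diagonal blocks can be \emph{trisected} into a single block and two possibly empty intervals, one on each side, each of at most half the total size. Trisect $T$, treat the outer intervals recursively, and merge the three parts one after the other. It suffices to do a merge in $O(n^{\omega})$ operations. So consider $\left[\begin{smallmatrix}T_1&C\\0&T_2\end{smallmatrix}\right]$, in which no nonzero block of $T_1$ or $T_2$ joins different colors. Let $C'$ be $C$ with its blocks that join equal colors replaced by zero. If
\begin{equation}\label{sylv}
XT_2-T_1X=C',
\end{equation}
then the similarity by $\left[\begin{smallmatrix}I&X\\0&I\end{smallmatrix}\right]$ replaces $C$ by $C-C'$, as required.

To solve (\ref{sylv}), trisect both $T_1$ and $T_2$, leaving a single block as it is. Solve the resulting equations recursively, from the bottom up and from left to right, and update the right sides by matrix products. We take every block of $X$ that joins equal colors to be zero; the corresponding blocks of the right sides then remain zero.

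At depth $k$ each side is cut into $O(2^k)$ intervals, each of which is a single block or has size at most $\nu=n/2^k$. The updates inside a pair of intervals of sizes $a$ and $b$ cost $O(\nu^{\omega-1}(\nu+a+b))$. The sum over all pairs is $O(4^k\nu^{\omega})$, and the sum over $k$ is $O(n^{\omega})$ because $\omega>2$.

At the bottom of the recursion, $T_1$ and $T_2$ are the companion matrices of coprime polynomials $f$ and $h=\sum h_jx^j$, of degrees $a$ and $b$. Regard the columns $\xi_j$ of $X$ and $c_j$ of the right side as elements of $\R/(f)$. With one extra unknown $\xi_b$, the equation is
\[
\xi_{j+1}=x\xi_j+c_j\quad(0\le j<b),\qquad \sum_{j=0}^bh_j\xi_j=0.
\]
Run the recurrence with $\xi_0=0$, and let $\eta$ be the resulting sum. Running it again with $\xi_0=-h^{-1}\eta$ gives the solution. This costs $O(ab+(a+b)^{1+\eps})=O(abn^{\eps})$, and the sum over all pairs of blocks is $O(n^{2+\eps})$.
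\end{proof}

The polynomial $g$ in the next lemma need not be irreducible, or even squarefree. We avoid factoring it by the dynamic evaluation principle of \cite{D5}.

\begin{lemma}\label{local}
Let $T$ be polycyclic, and let its diagonal blocks be companion matrices of powers of one polynomial $g$. In $O(n^{\omega})$ operations one can decompose $\F^n$ into submodules with pairwise coprime annihilators, and each of them into cyclic submodules whose annihilators are ordered by divisibility. The output consists of the generators and their annihilators.
\end{lemma}

\begin{proof}
Let $T$ have $m$ diagonal blocks and put $\delta=\deg g$, so that $m\delta\le n$.

Step 1: In $xI-T$, take the rows that are not first in their blocks and the columns that are not last in their blocks. They form a triangular submatrix with diagonal entries $-1$. With this submatrix, define $P'$, $P''$, $E$, and $K$ as in Step 2 of Lemma \ref{chains}, and put $P_0=P''K$. As in (\ref{stage}), $(xI-T)[E\;K]=L(I\oplus P_0)$. Here $[E\;K]$ and $L$ are invertible modulo every irreducible polynomial, and hence over $\R$. The matrix $P_0$ is $m$-by-$m$, and its weights have sum at most $n$.

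Step 2: A \emph{run} starts from $P_0$ and a nonconstant monic divisor $q$ of $g$. It follows Step 2 of Lemma \ref{chains}, but performs each elimination over $\R/(q)$. Suppose that the elimination tests an element $a$ for zero. If $\gcd(a,q)=1$, then $a$ is invertible. Otherwise replace $q$ by $\gcd(a,q)$, which makes $a$ zero. All earlier computations remain valid for the new modulus, so nothing is repeated.

Let $q_k$ be the modulus after the elimination on $P_k$. Modulo $q_k$, the selected submatrix is invertible and the rows of $P_k''$ are combinations of the rows of $P_k'$. So we may define $P_{k+1}=P_k''K_k/q_k$. Then (\ref{stage}) holds with $q_k$ in place of $x$, and its two transforming matrices are invertible modulo each irreducible factor of $q_k$. The weights decrease as before, so the run ends.

Let $\Sigma$ be the set of irreducible factors of the final modulus. It is nonempty, and its members divide every $q_k$. We do not compute $\Sigma$. We need only the \emph{$\Sigma$-part} of a divisor of $g$, that is, its largest divisor composed of members of $\Sigma$. This is its greatest common divisor with the $\delta$th power of the final modulus, and it costs $O(\delta^{1+\eps})$ by modular powering. The first run starts with $q=g$. Each later run starts with the preceding initial modulus divided by its $\Sigma$-part, and we stop when this is $1$. Thus the sets $\Sigma$ partition the irreducible factors of $g$. Accordingly $\F^n=\bigoplus\V_\Sigma$, in which $\V_\Sigma$ is the sum of the primary components that belong to $\Sigma$.

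Step 3: For a given run, define $X_k$ and $\Delta_k$ by (\ref{back}), with $q_k$ in place of $x$. The diagonal entries $f_j$ of $\Delta_0$ are products $q_0\cdots q_{k-1}$, so they and their $\Sigma$-parts $\phi_j$ are ordered by divisibility. We have
\begin{equation}\label{smith}
(xI-T)[E\;\;KX_0]=Y(I\oplus\Delta_0),
\end{equation}
in which $[E\;\;KX_0]$ and $Y$ are invertible modulo each member of $\Sigma$. Let $y_1,\dots,y_m$ be the last columns of $Y$. Localize (\ref{smith}) by inverting all polynomials prime to $\Sigma$. This shows that $\V_\Sigma$ is the direct sum of cyclic modules $\R/(\phi_j)$, generated by the $\Sigma$-components of the classes of the $y_j$.

For $\phi_j\ne1$, let $v_j$ be column $j$ of $KX_0$ reduced modulo $\phi_j$. By (\ref{smith}),
\[
(xI-T)v_j=\phi_jw_j,\qquad w_j\equiv(f_j/\phi_j)y_j\pmod{(xI-T)\R^n}.
\]
Comparison of degrees shows that $w_j$ is constant; it is the coefficient of $x^{\deg\phi_j-1}$ in $v_j$. Its class is annihilated by $\phi_j$, so it lies in $\V_\Sigma$. Since $f_j/\phi_j$ acts invertibly on $\V_\Sigma$, the $w_j$ are the required generators.

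Step 4: We count operations. Reducing $P_k$ modulo $q$ costs $O(m_kn^{1+\eps})$. The elimination costs $O(m_k^{\omega}\delta^{1+\eps})$, which is $O(\cost(m_k))$ because $\delta\le n/m_k$. The computation of $K_k$, of $P_{k+1}$, and of the $\Sigma$-part of $q_0\cdots q_k$ also costs $O(\cost(m_k))$. By Lemma \ref{product}, so does that of $X_k$, if each column is kept modulo its own $\phi_j$.

Since $\det\Delta_0=\prod_k q_k^{m_{k+1}}$, we have
\[
\sum_{k\ge1}m_k\le\sum_j\deg\phi_j=\dim\V_\Sigma .
\]
Also $m_0=m\le\dim\V_\Sigma$, since $g^m$ divides the characteristic polynomial of $T$. So the sum of all the $m_k$ over all the runs is at most $2n$, and by (\ref{cost}) the runs together cost $O(n^{\omega})$. The final multiplication by $K$ is done once for all the runs. The $\phi_j$ have total degree $n$, so by Lemma \ref{product} it costs $O(\cost(n))=O(n^{\omega})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frob}]
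Apply Theorem \ref{pencil} to $T-xI$. The coefficient of $x$ is nonsingular, so all the singular Kronecker blocks have the form $J_\ell-xI$. Hence $S_2^{-1}TS_2$ is the direct sum of the nonsingular matrix $B_2^{-1}B_1$ and singular Jordan blocks. Apply Lemmas \ref{polycyclic} and \ref{separate} to the nonsingular summand, and apply Lemma \ref{local} to each $T_g$. The sizes of the $T_g$ have sum at most $n$, so this costs $O(n^{\omega})$.

Including the nilpotent part, we now have submodules with pairwise coprime annihilators, each decomposed into cyclic summands. Express the generators, of which there are at most $n$, in the original basis. In each submodule, number them in order of decreasing degree of their annihilators. Let $w_i$ be the sum of the $i$th generators of the submodules that have one, and let $h_i$ be the product of their annihilators. Then $\F^n=\bigoplus\R w_i$, $\R w_i\cong\R/(h_i)$, and $h_{i+1}$ divides $h_i$. Corollary \ref{krylov} computes the vectors $T^jw_i$ with $0\le j<\deg h_i$, and these are the columns of $S$. For a pencil, apply this result to $B_2^{-1}B_1$.
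\end{proof}

Finally we return to forms. Over an algebraically closed field of characteristic not $2$, a canonical form for congruence is given in \cite[Theorem 2.1(a)]{HS08}. Its singular summands are the $J_k$. For a nonsingular $B$, its summands are read off from the Jordan form of the \emph{cosquare} $B^{-T}B$.

\begin{corollary}
Over an algebraically closed field of characteristic not $2$, the canonical form for congruence of an $n$-by-$n$ matrix, together with a transforming matrix, can be found using $O(n^{\omega})$ operations, the roots of two polynomials of degree at most $n$, and at most $n$ square roots.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, it suffices to treat a nonsingular $B$. We use the square root argument of \cite{HS06}. The Frobenius form of the cosquare and the roots of its minimal polynomial give its Jordan form, and hence the canonical matrix $C$. Theorem \ref{frob} gives a similarity between the cosquares of $B$ and $C$. After the congruence of $B$ by the same matrix, $B^{-T}B=C^{-T}C$. Then $M=B^{-1}C$ satisfies $M^TB=BM=C$.

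Compute the Frobenius form of $M$ and the roots of its minimal polynomial $h$. Power series square roots at these roots and the Chinese remainder theorem give a polynomial $f$ with $f^2\equiv x\pmod h$, in $O(n^2)$ operations. Evaluating $f$ at the companion blocks costs $O(n^2)$, so $f(M)$ costs $O(n^{\omega})$. Finally, $f(M)^TBf(M)=Bf(M)^2=C$.
\end{proof}

\end{document}
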